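# Algebraic off-diagonal order in Laughlin states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $m$, the one-body density matrix of the modulus of Laughlin's wave function at filling $1/m$ decays in the bulk as $|p-q|^{-m/2}$, as predicted by Girvin and MacDonald. Two-sided bounds hold uniformly in the number of particles. In the thermodynamic limit we obtain exact asymptotics, given for the $n$-body density matrix by a power of a Cauchy determinant.

## 1. Introduction

### 1.1. Outline of the main results

Let $\beta>0$ and consider the function
$$\Psi_N(z_1,\dots,z_N)=Z_N^{-1/2}\prod_{i<j}|z_i-z_j|^{\beta/2}\prod_{i=1}^N e^{-\beta|z_i|^2/4},$$
normalized in $L^2(\mathbb C^N)$. For $\beta=2m$ it is the modulus of Laughlin's wave function [La], that is, the bosonic state obtained by attaching $m$ flux quanta to each particle. Its square is the density of the one-component plasma $\mathbb P_N$ at inverse temperature $\beta$, whose particles fill the disc $D$ of radius $L=\sqrt N$ centred at $0$.

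Girvin and MacDonald [GM] predicted that the one-body density matrix of $\Psi_N$ decays as $|p-q|^{-m/2}$. This algebraic order underlies the composite boson picture of the fractional quantum Hall effect, and it is supported by simulations [CL]. The argument of [GM] assumes complete screening: the free energy of two half-charges placed in the plasma should tend to a constant as they separate. Exponential decay of correlations has recently been proved for $\beta\le2$ by Boursier and Leblé [BL], but that range contains no fractional filling. At large $\beta$ the plasma is expected to freeze.

Theorems 1.1 and 1.2 below establish the prediction for all $\beta>0$, with no screening hypothesis. The first gives the order of magnitude at all distances in the bulk, and the second gives the asymptotics.

The proof uses the transport method of Leblé and Serfaty [LS] and Serfaty [Se] (see also [BBNY]), applied on many scales as in Lambert, Leblé and Zeitouni [LLZ]. It rests on the local laws of Armstrong and Serfaty [AS]. Transport reduces the density matrix to an explicit factor times a correlation of local observables. The error is governed by the so-called anisotropy, whose smallness is derived in [LS], [Se] from expansions of the free energy. We prove the bound that we need, Proposition 3.1, directly, by rotating the particles inside a disc. Finally, the local observables are decoupled by localized translations, a device of Fröhlich and Pfister [FP] that was adapted to the plasma by Leblé [Le].

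### 1.2. Formulation of the main results

For $n$-tuples $\mathfrak p=(p_1,\dots,p_n)$ and $\mathfrak q=(q_1,\dots,q_n)$, the $n$-body density matrix is
$$\gamma_N(\mathfrak p;\mathfrak q)=\frac{N!}{(N-n)!}\int_{\mathbb C^{N-n}}\Psi_N(\mathfrak p,Y)\Psi_N(\mathfrak q,Y)\,dY .$$
Its diagonal is the $n$-th correlation function of $\mathbb P_N$. After division by $\sqrt{\gamma_N(\mathfrak p;\mathfrak p)\gamma_N(\mathfrak q;\mathfrak q)}$, it is the Hellinger affinity of the reduced Palm measures at $\mathfrak p$ and $\mathfrak q$.

We fix $\beta>0$ and $\kappa\in(0,1)$, and write $\langle z\rangle=1+|z|$. The relation $\asymp$ means that the ratio of the two sides lies between positive constants independent of $N$ and of the points, for all large $N$. The smallest distance between two entries of a tuple is denoted by $\operatorname{sep}$.

**Theorem 1.1.** *For $p,q\in\kappa D$ we have*
$$\gamma_N(p;q)\asymp\langle p-q\rangle^{-\beta/4}.$$
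*More generally, for each $n$ and all $\mathfrak p,\mathfrak q\in(\kappa D)^n$,*
$$\gamma_N(\mathfrak p;\mathfrak q)\asymp\prod_{i<j}\frac{|p_i-p_j|^{\beta/2}\,|q_i-q_j|^{\beta/2}}{\langle p_i-p_j\rangle^{\beta/4}\langle q_i-q_j\rangle^{\beta/4}}\ \prod_{i,j}\langle p_i-q_j\rangle^{-\beta/4}.$$

**Theorem 1.2.** *Let $o_N\in\kappa D$. Every sequence $N\to\infty$ has a subsequence along which, for each $n$ and some $\Lambda_n\in(0,\infty)$,*
$$\lim_{\operatorname{sep}(\mathfrak p,\mathfrak q)\to\infty}\ \limsup_{N}\ \left|\frac{\gamma_N(o_N+\mathfrak p;\,o_N+\mathfrak q)}{\big|\det\big((p_i-q_j)^{-1}\big)_{i,j=1}^n\big|^{\beta/4}}-\Lambda_n\right|=0 .$$
*In particular, every subsequential pointwise limit $\gamma(p;q)$ of $\gamma_N(o_N+p;o_N+q)$ satisfies*
$$\gamma(p;q)\sim\Lambda_1|p-q|^{-\beta/4}\qquad\text{as }|p-q|\to\infty .$$

We pass to subsequences because convergence of the local statistics of $\mathbb P_N$ is not known for general $\beta$. We do not compute $\Lambda_n$, and we make no claim near the boundary of $D$.

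**Corollary 1.3.** *Let $\beta=2m$. The largest eigenvalue of the kernel $\gamma_N(p;q)$ on $L^2(\kappa D)$ is of order $N^{1-m/4}$ for $m<4$, of order $\log N$ for $m=4$, and of order $1$ for $m>4$.*

*Proof.* Apply Theorem 1.1, with the Schur test for the upper bound and a constant trial function for the lower bound. ∎

Both theorems follow from a statement about point charges. For a configuration $X=\{z_1,\dots,z_N\}$ set
$$\mu=\pi^{-1}\mathbf 1_D\,dz,\qquad \xi=\sum_i\delta_{z_i}-\mu,\qquad U=\log|\cdot|*\xi .$$
Fix $\alpha_1,\dots,\alpha_k>0$, put $\alpha=\sum\alpha_j$, and for $\mathfrak x=(x_1,\dots,x_k)$ define
$$M_N(\mathfrak x)=N^{-\beta\alpha^2/4}\;\mathbb E\exp\Big(\beta\sum_j\alpha_jU(x_j)\Big),$$
where $\mathbb E$ is expectation under $\mathbb P_N$.

**Proposition 1.4.**

*(i) For $\mathfrak x\in(\kappa D)^k$ we have $M_N(\mathfrak x)\asymp\prod_{i<j}\langle x_i-x_j\rangle^{-\beta\alpha_i\alpha_j}$.*

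*(ii) Let $o_N\in\kappa D$. Every sequence $N\to\infty$ has a subsequence along which, for some $\Lambda\in(0,\infty)$,*
$$\lim_{\operatorname{sep}(\mathfrak x)\to\infty}\limsup_N\Big|M_N(o_N+\mathfrak x)\prod_{i<j}|x_i-x_j|^{\beta\alpha_i\alpha_j}-\Lambda\Big|=0.$$

**Remark.** For $\beta=2$, Fisher–Hartwig asymptotics of these moments, with explicit constants, are due to Webb and Wong [WW] for one charge and to Bourgade, Dubach, Hartung and Keles [BDHK] for several. For general $\beta$, joint exponential moments of a regularized potential are computed in [LLZ]. The one-dimensional analogue goes back to Lenard [Len]; see [CMNN] for all $\beta$.

### 1.3. Derivation of Theorems 1.1 and 1.2 from Proposition 1.4

On $D$, the function $\log|\cdot|*\mu$ equals $|z|^2/2$ plus a constant. Take $k=2n$ and all $\alpha_j=1/2$. The definition of $\gamma_N$ then gives
$$\gamma_N(\mathfrak p;\mathfrak q)=b_{N,n}\,M_{N-n}(\mathfrak p,\mathfrak q)\prod_{i<j}|p_i-p_j|^{\beta/2}|q_i-q_j|^{\beta/2},\tag{1.1}$$
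where $b_{N,n}$ does not depend on the points.

Set $\mathfrak q=\mathfrak p$ and integrate over $(\kappa D)^n$. The left side becomes the $n$-th factorial moment of the number of particles in $\kappa D$. This is of order $N^n$, since the empirical measure, rescaled by $L$, converges to the uniform law on the unit disc. By item (i), used with a slightly larger $\kappa$, the right side is of order $b_{N,n}N^n$. Hence $b_{N,n}\asymp1$, and Theorem 1.1 follows.

For Theorem 1.2, choose by a diagonal argument a subsequence along which, for every $n$, the numbers $b_{N,n}$ converge and item (ii) holds for $M_{N-n}$. Then combine (1.1) with Cauchy's determinant formula.

## 2. Transport of the plasma

### 2.1. Conventions and the local law

For a kernel $K$ and a measure $\nu$ write
$$Q(K)=\iint_{x\ne y}K(x,y)\,d\xi(x)\,d\xi(y),\qquad I(\nu)=-\iint\log|x-y|\,d\nu(x)\,d\nu(y).$$
The density of $\mathbb P_N$ is proportional to
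$$\exp\Big(\frac\beta2Q(\log|x-y|)-\beta\sum_i\zeta(z_i)\Big),\tag{2.1}$$
where $\zeta=0$ on $D$ and $\zeta(z)=\frac12(|z|^2-N)-N\log(|z|/L)$ outside $D$.

Put $r_i=\frac14\min(1,\min_{j\ne i}|z_i-z_j|)$ and $\widehat U=U+\sum_i\log^+(r_i/|\cdot-z_i|)$. The following estimates are the input for all that follows.

**Theorem 2.1** ([AS], [SS]). *There are $c,C>0$, depending on $\beta$ and $\kappa$, such that for large $N$*
$$\log\mathbb E\exp\Big(c\int_{B(x,u)}|\nabla\widehat U|^2\Big)\le Cu^2\qquad\text{if }u\ge1,\ B(x,u)\subset\kappa D,$$
$$\log\mathbb E\exp\Big(c\int_{\mathbb C}|\nabla\widehat U|^2+c\sum_i\zeta(z_i)\Big)\le CN .$$

The first bound is the local law [AS, Theorem 1], with squares replaced by discs through a covering. The second is the global energy bound that follows from [SS, Theorem 1]. See [LLZ, §2.2] for the formulation with the background $\mu$.

Fix a smooth radial probability density $\varrho$ supported in $B(0,1)$. Set $\varrho_u=u^{-2}\varrho(\cdot/u)$, $U_u=\varrho_u*U$, and
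$$e(x,u)=u^{-2}\int_{B(x,u)}\big(1+|\nabla U_1|^2\big).$$
The symbol $\mathsf e_u$ stands for a nonnegative random variable, which may change from line to line, such that
$$\log\mathbb E\exp(t\,\mathsf e_u)\le Ct\qquad\text{for }0\le t\le cu^2 .$$
Writing $\|\cdot\|_p$ for the norm in $L^p(\mathbb P_N)$, we have $\|\mathsf e_u\|_p\le Cp$. By Hölder's inequality, a combination of variables $\mathsf e_{u'}$, $u'\ge u$, with nonnegative coefficients of bounded sum is again an $\mathsf e_u$.

The discs $B(z_i,r_i)$ are disjoint, so $|\nabla\varrho*(U-\widehat U)|\le C$. Theorem 2.1 and Jensen's inequality therefore give
$$e(x,u)=\mathsf e_u\quad(x\in\kappa D,\ u\ge1),\qquad N^{-1}\sum_i\zeta(z_i)=\mathsf e_L .\tag{2.2}$$
Here the global bound is used when $u$ exceeds a small multiple of $L$.

A *bump at $(x,u)$*, where $u\ge1$, is a smooth scalar or vector function $\phi$ supported in $B(x,Cu)$ with $|\nabla^l\phi|\le C_lu^{-l}$ for all $l$. A *strain field at $(x,u)$* is $u$ times a vector bump. We identify vectors with complex numbers.

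The pair $(x,u)$ is *interior* if $x\in\kappa D$ and $1\le u\le cL$, with $c$ so small that all discs $B(x,Cu)$ met in the argument lie in $\frac{1+\kappa}2D$. Since $\kappa$ is arbitrary, earlier statements may always be used with a larger $\kappa$. Constants may depend on $\beta$, $\kappa$, the charges and the constants in these definitions, but not on $N$, on positions or on scales.

### 2.2. Deterministic estimates

Let $\mathsf n(y)=1+\#(X\cap B(y,1))$.

**Lemma 2.2.** *For $u\ge1$ and a bump $\phi$ at $(x,u)$,*
$$\int_{B(x,u)}\mathsf n^2\le Cu^2e(x,Cu),\qquad\int_{B(x,u)}|\nabla U|\le Cu^2e(x,Cu)^{1/2},\qquad|\xi(\phi)|\le Cu\,e(x,Cu)^{1/2}.$$

*Proof.* Test the identity $\Delta U_1=2\pi\varrho*\xi$ against a cutoff equal to $1$ on $B(y,2)$. This gives $\mathsf n(y)\le C+C\int_{B(y,3)}|\nabla U_1|$, and the first bound follows. By Newton's theorem,
$$|\nabla U-\nabla U_1|(y)\le\int_{B(y,1)}|y-z|^{-1}\,d|\xi|(z),$$
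which gives the second. The third follows from $2\pi\xi(\phi)=-\int\nabla U\cdot\nabla\phi$. ∎

Since $|\xi|(B(y,1))\le\mathsf n(y)$, we also have, for any set $S$ and $s\ge1$,
$$(|\xi|\otimes|\xi|)\{(x,y):x\in S,\ |x-y|\le s\}\le Cs^2\int_{\operatorname{dist}(y,S)\le Cs}\mathsf n(y)^2\,dy.\tag{2.3}$$

**Lemma 2.3.**

*(i) Let $K$ be a bump at $(a,u)$ in the first variable and at $(a',u')$ in the second, with the corresponding bounds on mixed derivatives. Then $K=\sum_lc_l\,\phi_l\otimes\phi_l'$, where $\sum|c_l|\le C$ and $\phi_l,\phi_l'$ are bumps at $(a,u)$ and $(a',u')$. Consequently*
$$\Big|\iint K\,d\xi\,d\xi\Big|\le Cuu'\big(e(a,Cu)+e(a',Cu')\big).$$

*(ii) If $K$ is supported in $B(a,Cu)^2$ and $|\nabla^lK(x,y)|\le C_l|x-y|^{-l}$ for all $l\ge0$, then*
$$|Q(K)|\le Cu^2\log(2u)\,e(a,Cu).$$

*Proof.* (i) Expand $K$ in a Fourier series on a product of two squares and multiply by cutoffs. The coefficients decay faster than any power, so the cube root of the modulus of each can be absorbed into each of the two factors. Then apply Lemma 2.2.

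(ii) Decompose $K$ smoothly according to the size of $|x-y|$. The part with $|x-y|\le2$ is bounded by (2.3). For dyadic $s$ with $1\le s\le Cu$, split the part with $|x-y|\asymp s$ into $O(u^2/s^2)$ kernels as in (i). These have scale $s$, vanish on the diagonal, and have centres on a grid of mesh $s$. By bounded overlap, their total contribution is at most $Cu^2e(a,Cu)$. Sum over $s$. ∎

For a smooth compactly supported vector field $v$, define its *anisotropy* $A(v)$ by
$$[v](x,y)=\frac{v(x)-v(y)}{x-y},\qquad A(v)=Q(\operatorname{Re}[v]).$$
For $\lambda\ge1$ let $g_\lambda=\varrho_\lambda*\varrho_\lambda*\log|\cdot|$. Then $\nabla g_\lambda(z)=(1-\omega_\lambda(z))z/|z|^2$, where $\omega_\lambda$ is a radial bump supported in $B(0,2\lambda)$ with $\omega_\lambda(0)=1$. Put
$$A_\lambda(v)=Q\big(\omega_\lambda(x-y)\operatorname{Re}[v]\big),\qquad b_v(y)=\int\varrho_\lambda(y-x)\big(v(x)-v(y)\big)\,d\xi(x).$$

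**Lemma 2.4.** *For a strain field $v$ at $(a,u)$ and $1\le\lambda\le u$,*
$$|A(v)-A_\lambda(v)|\le C\int_{B(a,Cu)}\big(|\nabla U_\lambda|^2+|b_v|^2\big),\tag{2.4}$$
$$|A(v)|\le Cu^2e(a,Cu).\tag{2.5}$$
*Moreover, $\lambda b_v(y)$ is the integral against $\xi$ of a bump at $(y,\lambda)$.*

*Proof.* We use the stress tensor, as in [LS], [Se]. We have
$$A(v)-A_\lambda(v)=2\int v\cdot\nabla(g_\lambda*\xi)\,d\xi=2\int\nabla U_\lambda\cdot\varrho_\lambda*(v\xi),$$
and $\varrho_\lambda*(v\xi)=(2\pi)^{-1}v\,\Delta U_\lambda+b_v$. The field $\Delta U_\lambda\nabla U_\lambda$ is the divergence of $\nabla U_\lambda\otimes\nabla U_\lambda-\frac12|\nabla U_\lambda|^2\mathrm{Id}$. Integration by parts gives (2.4). For (2.5), take $\lambda=1$ and use (2.3) and $|b_v|\le C\mathsf n$. The last assertion follows from $|\nabla^lv|\le C_l\lambda^{1-l}$ for $l\ge1$. ∎

### 2.3. The change of variables

Let $\Phi=\mathrm{id}+v$ be a diffeomorphism preserving $D$, with $v$ compactly supported. Write $\Phi_*\mu=\mu-\nu$, let $J$ be the Jacobian of $\Phi$, and set
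$$W=W(\Phi)=\sum_i\log J(z_i)+\frac\beta2Q\big(\log|1+[v]|\big).$$
For every nonnegative function $F$ of the configuration,
$$\mathbb E\big[e^{\beta\nu(U)}F\big]=e^{\beta I(\nu)/2}\;\mathbb E\Big[(F\circ\Phi)\,e^{W}\,e^{-\beta\sum_i(\zeta\circ\Phi-\zeta)(z_i)}\Big].\tag{2.6}$$
Indeed, adding $\beta\nu(U)$ to the exponent in (2.1) replaces $\xi$ by $\xi+\nu$ and adds $\beta I(\nu)/2$. The substitution $z_i\mapsto\Phi(z_i)$ then turns $\xi+\nu$ into $\Phi_*\xi$. The last factor in (2.6) equals $1$ when $v$ is supported in $D$.

Given $x_1,\dots,x_k\in\kappa D$ and $1\le R\le L$, put $d(z)=R+\min_j|z-x_j|$. Call a smooth compactly supported field $V$ *$(T,R)$-admissible* if
$$|\nabla^lV|\le C_l\,T\,d^{-1-l}\quad(l\ge0),\qquad T\le cR^2,$$
where $c$ is small in terms of the constants $C_l$.

We use a partition of unity $\sum_u\chi_u=1$ indexed by $u=R,2R,4R,\dots$. Take a cutoff $\theta$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and define
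$$\sum_{u'\le u}\chi_{u'}(z)=1-\prod_j\big(1-\theta((z-x_j)/u)\big).$$
Each $\chi_u$ is a sum of at most $k$ bumps at the pairs $(x_j,u)$, all supported where $d\asymp u$. We call these bumps *pieces*.

**Lemma 2.5.** *Let $V$ be $(T,R)$-admissible and vanish on $\partial D$. Let $\Phi=\mathrm{id}+v$ be the time-one map of the field $V/(1-t\operatorname{div}V)$, $0\le t\le1$.*

*(i) We have $\Phi_*\mu=\mu-\nu$ with $\nu=\pi^{-1}\mathbf 1_D\operatorname{div}V$. The fields $v$ and $v-V$ vanish off the support of $V$, and*
$$|\nabla^lv|\le C_lTd^{-1-l},\qquad|\nabla^l(v-V)|\le C_lT^2d^{-3-l}.$$

*(ii) We have*
$$\Big|W-\frac\beta2A(v)\Big|\le\Big(\frac{T^2\log(2R)}{R^2}+\frac TR\Big)\mathsf e_R .$$
*The term $T/R$ can be omitted if $\operatorname{div}V=0$.*

*Proof.* (i) The densities $\pi^{-1}(1-t\operatorname{div}V)$ solve the continuity equation for the flow, which fixes $\partial D$. After the disc $B(z,d(z)/2)$ is rescaled to unit size, the field and all its derivatives are $O(Td(z)^{-2})$. The estimates are then the usual first and second order bounds for the flow of a small field.

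(ii) Let $\psi(w)=\log|1+w|-\operatorname{Re}w$. This function vanishes to second order at $0$, and $|[v]|\le1/2$. Multiply $\psi([v])$ by a piece of scale $u$ in one variable and a piece of scale $u'\ge u$ in the other. There are two cases.

* The supports are at distance at least $cu'$. The product is then $T^2(uu')^{-2}$ times a kernel as in Lemma 2.3(i), and it contributes at most $T^2(uu')^{-1}\mathsf e_R$.
* We have $u\asymp u'$ and both supports lie in one disc $B(x_j,Cu)$. The product is then $T^2u^{-4}$ times a kernel as in Lemma 2.3(ii), and it contributes at most $T^2u^{-2}\log(2u)\,\mathsf e_R$.

Summation gives $|Q(\psi([v]))|\le T^2R^{-2}\log(2R)\,\mathsf e_R$.

It remains to treat $\sum\log J(z_i)=\xi(\log J)+\mu(\log J)$, which is zero if $\operatorname{div}V=0$. Lemma 2.2 gives $|\xi(\chi_u\log J)|\le Tu^{-1}\mathsf e_R$. Since $\mu(J-1)=0$, we have $|\mu(\log J)|\le CT^2\int d^{-4}\le CT^2R^{-2}$. ∎

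### 2.4. First consequences

**Lemma 2.6.** *Let $(x,u)$ be interior, let $\phi$ be a bump at $(x,u)$, and let $p\ge1$. Then*
$$\|\xi(\phi)\|_p\le Cp,\qquad\|\nabla U_u(x)\|_p\le Cp/u .$$
*A kernel as in Lemma 2.3(ii), with $(a,u)$ interior, satisfies $\mathbb E|Q(K)|\le Cu^2$.*

*Proof.* Both $\xi(\phi)$ and the components of $u\nabla U_u(x)$ have the form $Y=u^{-1}\int\nabla U\cdot w$ with $w$ a vector bump. Apply Lemma 2.5 with $V=\pm w/u$, $T=1$ and $R=u$. Then $\nu(U)=\mp Y/\pi$ and $I(\nu)\le C\int|V|^2\le C$, while $|W|\le\mathsf e_u$ by (2.5). For large $u$, formula (2.6) gives $\mathbb Ee^{\beta|Y|/\pi}\le C$. For bounded $u$, use Lemma 2.2 and (2.2).

For the last assertion, repeat the proof of Lemma 2.3(ii). Scale $s$ now contributes $O(u^2/s^2)$ in expectation. ∎

**Lemma 2.7.** *Let $w$ be a divergence-free strain field at an interior pair $(a,r)$. For $0<s\le1$,*
$$\mathbb P_N\big(|A(w)|\ge sr^2\big)\le2\exp\big(-cs^2r^2/\log(2r)\big).$$

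*Proof.* Apply Lemma 2.5 with $V=\pm tw$, $T=tr^2$ and $R=r$, and apply (2.5) to $v-V$. We obtain
$$\Big|W\mp\frac\beta2tA(w)\Big|\le t^2r^2\log(2r)\,\mathsf e_r .$$
Since $\nu=0$, we have $\mathbb Ee^W=1$. If $t^2\log(2r)\le c$, the Cauchy–Schwarz inequality gives
$$\mathbb E\exp\big(\pm\beta tA(w)/4\big)\le\exp\big(Ct^2r^2\log(2r)\big).$$
Take $t$ to be a small multiple of $s/\log(2r)$ and use Markov's inequality. ∎

Fix $\kappa<\kappa_1<\kappa_2<\kappa_3<1$. Let $\nu_0$ be the dilation by $L$ of a fixed smooth radial probability density supported in $\{\kappa_1<|z|<\kappa_2\}$. As in [LLZ], the potential averaged against $\nu_0$ is controlled with the help of a scaling argument.

**Lemma 2.8.** *For every real $t$, we have $\mathbb Ee^{\beta t\nu_0(U)}\le C_t$ for large $N$.*

*Proof.* Let $V(z)=\frac t2\big(\nu_0(B(0,|z|))/\bar z-z/N\big)\theta(z/L)$. This field is $L^{-1}$ times a bump at $(0,L)$. It vanishes on $\partial D$ and yields $\nu=t(\nu_0-\mu/N)$, so $I(\nu)\le C$. By Lemma 2.5 and (2.5), $|W|\le\mathsf e_L$.

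Outside $D$ we have $|v|\le C\operatorname{dist}(\cdot,D)/N$, $|\nabla\zeta|\le2\operatorname{dist}(\cdot,D)$ and $\zeta\asymp\operatorname{dist}(\cdot,D)^2$. Hence $|\zeta\circ\Phi-\zeta|\le C\zeta/N$. Now (2.2) and (2.6) show that every exponential moment of $\nu_0(U)-\mu(U)/N$ is bounded. Finally,
$$\frac{\mu(U)}N=\frac1{2N}\Big(\sum_i|z_i|^2-\frac{N^2}2\Big)-\frac1N\sum_i\zeta(z_i).$$
By homogeneity, $\frac\beta2\sum|z_i|^2$ has the Gamma law with parameter $N+\beta N(N-1)/4$. So both terms have bounded exponential moments of every order. ∎

## 3. Smallness of the anisotropy

### 3.1. The estimate and its multiscale form

The bound (2.5) loses a constant on every dyadic scale, and these losses would change the exponent in Theorem 1.1. We need a summable improvement. Set $\varepsilon=1/200$.

**Proposition 3.1.** *For a strain field $v$ at an interior pair $(x,u)$ with $u$ large,*
$$\mathbb E\exp\big(u^{\varepsilon-2}|A(v)|\big)\le C .$$

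**Corollary 3.2.** *Let $V$ be $(1,R)$-admissible and supported in $\kappa_3D$, with $R$ large. Let $W$ be as in Lemma 2.5. Then*
$$\mathbb E\exp\big(cR^\varepsilon|A(V)|\big)\le C,\qquad\mathbb E\exp\big(cR^\varepsilon|W|\big)\le C .$$

*Proof.* Each $u^2\chi_uV$ is a sum of boundedly many strain fields at interior pairs of scale comparable to $u$. Hence $\mathbb E\exp(cu^\varepsilon|A(\chi_uV)|)\le C$. Convexity of the exponential, with weights proportional to $u^{-\varepsilon}$, gives the first bound. The same argument applies to $v$, and Lemma 2.5(ii) then gives the second. ∎

### 3.2. Proof of Proposition 3.1

The anisotropy is essentially the integral of $\bar\partial v$ against a local shear stress. Turning the contents of a disc by a right angle reverses the stress inside it, and for most centres this costs little energy. If the mean stress in the disc were large, either the original or the turned configuration would exhibit the rare event of Lemma 2.7.

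Put $r=u^{1/2}$ and $\lambda=u^{1/12}$. We write $\operatorname{av}$ for the mean over centres $a$ in a disc $B(x,Cu)$ containing the support of $v$.

**Step 1. Reduction to the mean stress.** Define
$$\sigma(y)=\iint_{z\ne z'}\varrho_\lambda(z-y)\,\omega_\lambda(z-z')\,\frac{\bar z-\bar z'}{z-z'}\,d\xi(z)\,d\xi(z'),\qquad\Sigma(a)=\frac1{\pi r^2}\int_{B(a,r)}\sigma .$$
The value $\sigma(y)$ depends only on $\xi$ in $B(y,3\lambda)$. By Lemma 2.3(ii),
$$\|\sigma(y)\|_p+\|\Sigma(a)\|_p\le Cp\log r.\tag{3.1}$$

By (2.4) and Lemma 2.6, $\|A(v)-A_\lambda(v)\|_p\le Cp^2u^2\lambda^{-2}$. Insert $1=\int\varrho_\lambda(z-y)\,dy$ into $A_\lambda(v)$. For $z,z'\in B(y,3\lambda)$ we have
$$[v](z,z')=\partial v(y)+\bar\partial v(y)\frac{\bar z-\bar z'}{z-z'}+O(\lambda/u).$$
Using (2.3) for the error, we get
$$A_\lambda(v)=\operatorname{Re}\int\bar\partial v\,\sigma+\frac12\int\operatorname{div}v(y)\;Q\big(\varrho_\lambda(z-y)\omega_\lambda(z-z')\big)\,dy+O\big(\lambda^3u\,e(x,Cu)\big).$$

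The form $Q$ in the second term is the full double integral minus $\sum_i\varrho_\lambda(z_i-y)$. By Lemmas 2.3(i) and 2.6, it equals $-1/\pi$ up to an error of $L^p$ norm at most $Cp^2\lambda^{-2}$. The constant does not contribute, because $\int\operatorname{div}v=0$. In the first term, replacing $\sigma$ by $\Sigma$ costs at most $C(r/u)\int_{B(x,Cu)}|\sigma|$. Altogether,
$$\|u^{-2}A(v)\|_p\le C\,\big\|\operatorname{av}|\Sigma|\big\|_p+Cp^2\lambda^{-2}.\tag{3.2}$$

**Step 2. Turning a disc.** Fix $a$ and let $B=B(a,r)$. Let $\mathcal Rz=a+i(z-a)$ on $B$ and $\mathcal Rz=z$ elsewhere. This map preserves Lebesgue measure and $\mu$. Primes will refer to the configuration $X'=\mathcal RX$. The measure
$$\eta=\xi'-\xi=\mathcal R_*(\mathbf 1_B\xi)-\mathbf 1_B\xi$$
has total mass zero.

For $\vartheta\in\{1,i\}$, choose a divergence-free strain field $w_\vartheta$ at $(a,r)$ that equals $\vartheta(\bar z-\bar a)$ on $B(a,2r)$. It is obtained by cutting off a stream function. Define $\mathcal E(a)=r^{-2}(\mathcal E_1+\mathcal E_2+\mathcal E_3)$, where
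$$\begin{aligned}
\mathcal E_1&=\int_{B(a,Cr)}\Big(|\nabla U_\lambda|^2+\sum_\vartheta|b_{w_\vartheta}|^2\Big),\\
\mathcal E_2&=\lambda^2\log r\int_{\operatorname{dist}(y,\partial B)\le C\lambda}\mathsf n(y)^2\,dy+\sum_{z\in X\cap B,\ z'\in X\setminus B}\log^+\frac{r^{-2}}{|\mathcal Rz-z'|},\\
\mathcal E_3&=\int|\widehat\eta(\tau)|^2\,|\tau|^{-2}(1+\lambda|\tau|)^{-4}\,d\tau .
\end{aligned}$$
We claim that
$$\log\frac{\Psi_N(X)^2}{\Psi_N(X')^2}\le Cr^2\mathcal E(a),\tag{3.3}$$
$$\big|A'(w_\vartheta)-A(w_\vartheta)+2\pi r^2\operatorname{Re}(\vartheta\Sigma(a))\big|\le Cr^2\mathcal E(a).\tag{3.4}$$
In both proofs we use that the integral of $(\mathsf n')^2$ over an annulus centred at $a$ is at most four times that of $\mathsf n^2$.

For (3.3), split $\log|\cdot|$ in (2.1) into $g_\lambda$ and a remainder. With $\eta_\lambda=\varrho_\lambda*\eta$,
$$Q(g_\lambda)-Q'(g_\lambda)=I(\eta_\lambda)-2\eta_\lambda(U_\lambda),\qquad I(\eta_\lambda)\le C\mathcal E_3 .$$
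Since $\eta_\lambda$ has mass zero, we may subtract from $U_\lambda$ its mean on $B(a,3r)$ and cut it off outside $B(a,2r)$. The Cauchy–Schwarz and Poincaré inequalities then give $|\eta_\lambda(U_\lambda)|\le C\sqrt{\mathcal E_1\mathcal E_3}$.

The remainder lies between $-\log^+(2\lambda/|\cdot|)$ and $0$, and only pairs on opposite sides of $\partial B$ contribute to its variation. Terms involving $\mu$ are at most $C\mathcal E_2$, because the remainder has $L^1$ norm $O(\lambda^2)$. Pairs of particles of $X$ contribute a nonpositive amount. Pairs of particles of $X'$ contribute at most $C\mathcal E_2$, by (2.3). This proves (3.3).

For (3.4), apply (2.4) to both configurations. We have $\int|\nabla U_\lambda'-\nabla U_\lambda|^2=2\pi I(\eta_\lambda)$. Since $w_\vartheta$ is linear near $B$, the difference $b'_{w_\vartheta}-b_{w_\vartheta}$ is the convolution of $\eta$ with $-\vartheta\bar z\varrho_\lambda(z)$. By Plancherel's theorem, its squared $L^2$ norm is at most $C\mathcal E_3$. So we may replace $A,A'$ by $A_\lambda,A'_\lambda$.

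Insert $1=\int\varrho_\lambda(z-y)\,dy$ again to obtain
$$A_\lambda'(w_\vartheta)-A_\lambda(w_\vartheta)=\operatorname{Re}\Big(\vartheta\int_{B(a,r+3\lambda)}(\sigma'-\sigma)\Big).$$
On $B(a,r-3\lambda)$ we have $\sigma'\circ\mathcal R=-\sigma$. By (2.3), the remaining annulus contributes $O(\mathcal E_2)$. This proves (3.4).

**Step 3. Control of $\mathcal E_1$, $\mathcal E_2$ and $\mathcal E_3$.** We show that
$$\|\operatorname{av}\mathcal E\|_p\le Cp^2\lambda^{-2}.\tag{3.5}$$
For $\mathcal E_1$, this follows from Lemmas 2.4 and 2.6.

The first term of $\mathcal E_2$ has mean at most $Cr\lambda^3\log r\;e(x,Cu)$. This suffices, since $r=\lambda^6$. In the second term $\mathcal Rz=(1-i)a+iz$, so each pair contributes at most $Cr^{-4}$ to the integral over $a$. Only pairs at distance at most $3r$ occur. By (2.3), the mean of this term is at most $Cr^{-2}e(x,Cu)$.

For $\mathcal E_3$, take the origin at $a$ and put $f=\widehat{\mathbf 1_B\xi}$. Then $\widehat\eta$ is the difference between a rotation of $f$ and $f$. Since $\mathbf 1_B\xi$ is supported in $B$, the function $f$ is reproduced by convolution with the Fourier transform of a bump at $(a,r)$. Hence
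$$\sup_{|\tau|\le1/r}|\nabla f(\tau)|^2\le Cr^4\int|f(\tau)|^2(1+r|\tau|)^{-6}\,d\tau .$$
We use this for $|\tau|\le1/r$ and the triangle inequality elsewhere. The result is
$$\mathcal E_3\le C\int|f|^2H,\qquad H(\tau)=r^2(1+r|\tau|)^{-2}(1+\lambda|\tau|)^{-4}.$$

Let $\tilde\xi$ be $\xi$ multiplied by a bump at $(x,u)$ that equals $1$ on all the discs $B$. The Fourier transform of a disc satisfies
$$|\widehat{\mathbf 1_B}|^2\le Cr^2P,\qquad P(\tau)=r^2(1+r|\tau|)^{-3}.$$
Plancherel's theorem in the variable $a$ gives
$$r^{-2}\operatorname{av}\mathcal E_3\le Cu^{-2}\int|\widehat{\tilde\xi}|^2\,(H*P).\tag{3.6}$$
In the convolution at $\tau$, one of the two arguments has modulus at least $|\tau|/2$. Since $\int P\le C$ and $\int H\le C\log r$, it follows that $H*P\le C(H+P\log r)$.

For $0<s\le r$ we have
$$\Big\|\int_{|\tau|\le1/s}|\widehat{\tilde\xi}|^2\Big\|_p\le C\Big\|\int|\varrho_s*\tilde\xi|^2\Big\|_p\le Cp^2u^2\min(s^{-2},s^{-4}),$$
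by Lemma 2.6 if $s\ge1$ and by (2.3) if $s\le1$. Summing over $s=r,r/2,r/4,\dots$, we bound the $L^p$ norm of (3.6) by
$$Cp^2\sum_s\min(s^{-2},s^{-4})\Big(s^2\min(1,s/\lambda)^4+\frac{s^3\log r}r\Big)\le Cp^2\Big(\lambda^{-2}+\frac{\log r}r\Big).$$
This proves (3.5).

**Step 4. Conclusion.** Put $s=\lambda^{-1/3}$ and consider the event
$$\mathcal B_a=\{\mathcal E(a)\le\lambda^{-1},\ |\Sigma(a)|\ge s\}.$$
By (3.4), on this event one of the four numbers $|A(w_\vartheta)|$, $|A'(w_\vartheta)|$ is at least $sr^2$. The map $X\mapsto X'$ preserves Lebesgue measure. So (3.3) and Lemma 2.7 give, for large $u$,
$$\mathbb P_N(\mathcal B_a)\le4\big(1+e^{Cr^2/\lambda}\big)\exp\Big(-\frac{c\,r^2}{\lambda^{2/3}\log(2r)}\Big)\le e^{-r}.$$

For every $a$ we have
$$|\Sigma(a)|\le s+|\Sigma(a)|\big(\lambda\mathcal E(a)\big)^{1/2}+|\Sigma(a)|\,\mathbf 1_{\mathcal B_a}.$$
Average over $a$, and use the Cauchy–Schwarz inequality together with (3.1) and (3.5):
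$$\big\|\operatorname{av}|\Sigma|\big\|_p\le s+Cp^2\lambda^{-1/2}\log r+Cp\,e^{-r/(2p)}\log r\le Cp^2\lambda^{-1/3}.$$

By (3.2), the variable $Y=u^{-2}|A(v)|$ satisfies $\|Y\|_p\le Cp^2u^{-1/36}$ for all $p\ge1$. Hence
$$\mathbb P_N(Y>u^{-1/72})\le C\exp(-cu^{1/144}).$$
Also $Y\le\mathsf e_u$ by (2.5). One more application of the Cauchy–Schwarz inequality gives
$$\mathbb Ee^{u^\varepsilon Y}\le\exp(u^{\varepsilon-1/72})+C\exp\big(Cu^\varepsilon-cu^{1/144}\big)\le C .\qquad∎$$

## 4. Computation of the moments

### 4.1. Reduction to local observables

Fix a large $R$, let $N$ be large in terms of $R$, and let $\mathfrak x\in(\kappa D)^k$. Put
$$\nu_{\mathfrak x}=\sum_j\alpha_j\varrho_R(\cdot-x_j),\qquad\nu=\nu_{\mathfrak x}-\alpha\nu_0 .$$
The field $\frac12\nabla\log|\cdot|*\nu$ has divergence $\pi\nu$ and satisfies the admissibility bounds with $T=1$ on $D$. We modify it in two ways that keep these properties.

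1. Outside $\kappa_2D$ it is divergence-free with zero flux, so it has a stream function. We cut this function off between $\kappa_2D$ and $\kappa_3D$.
2. If $\operatorname{sep}(\mathfrak x)\ge20R$, then on $B(x_j,8R)$ the field differs from $\frac{\alpha_j}2\nabla\log|\cdot|*\varrho_R(\cdot-x_j)$ by a divergence-free field. We write this difference as $\nabla^\perp\psi_j$ with $\psi_j(x_j)=0$, and subtract $\nabla^\perp\big(\psi_j\,\theta((\cdot-x_j)/4R)\big)$.

The resulting field $V$ is $(1,R)$-admissible and supported in $\kappa_3D$. Let $\Phi$ and $W$ be given by Lemma 2.5, and set
$$G=e^{\beta\alpha\nu_0(U)},\qquad f_j=\exp\big(\beta\alpha_j(U-U_R)(x_j)\big).$$
Then $\exp\big(\beta\sum\alpha_jU(x_j)\big)=e^{\beta\nu(U)}G\prod_jf_j$, and we apply (2.6).

The function $\phi_0=\log|\cdot|*\nu_0$ is constant on $\kappa_1D$. So $\phi_0\circ\Phi-\phi_0$ is $N^{-1}$ times a bump at $(0,L)$. Moreover,
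$$\log\frac{G\circ\Phi}G=\beta\alpha\,\xi(\phi_0\circ\Phi-\phi_0)-\beta\alpha\,\nu(\phi_0).$$
By Lemma 2.2, the first term has modulus at most $L^{-1}\mathsf e_L$. Add it to $W$ and call the sum $\widetilde W$. The deterministic terms combine into
$$I(\nu)-2\alpha\,\nu(\phi_0)=I(\nu_{\mathfrak x})-\alpha^2I(\nu_0),\qquad I(\nu_0)=-\log L+\text{const}.$$
We arrive at the factorization
$$M_N(\mathfrak x)=c_0\,e^{\beta I(\nu_{\mathfrak x})/2}\;\mathbb E\Big[e^{\widetilde W}G\prod_jf_j\circ\Phi\Big],\tag{4.1}$$
where $c_0>0$ is independent of $N$, $R$ and $\mathfrak x$. By Corollary 3.2 and Lemma 2.8,
$$\mathbb E\exp\big(cR^\varepsilon|\widetilde W|\big)\le C,\qquad\|G\|_4+\|G^{-1}\|_4\le C.\tag{4.2}$$

Note that $(U-U_R)(x)=\xi(\varphi_R(\cdot-x))$, where $\varphi_R=\log|\cdot|-\varrho_R*\log|\cdot|$ satisfies
$$-\log^+(R/|z|)\le\varphi_R(z)\le0,\qquad|\nabla\varphi_R(z)|\le1/|z|.\tag{4.3}$$
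In particular $U-U_R\le CR^2$.

### 4.2. Proof of item (i) of Proposition 1.4

Take $R$ to be a large constant. Then
$$I(\nu_{\mathfrak x})=-2\sum_{i<j}\alpha_i\alpha_j\log\langle x_i-x_j\rangle+O(1),$$
so we must bound the expectation in (4.1) from above and below. The upper bound follows from (4.2) and $f_j\le C$.

For the lower bound, by Jensen's inequality and (4.2), it suffices to show that $\mathbb E\log(f_j\circ\Phi)\ge-C$. The map $\Phi$ is bi-Lipschitz with constant $2$, so (4.3) gives
$$\log(f_j\circ\Phi)\ge-C\sum_i\log^+\frac{2R}{|z_i-\Phi^{-1}(x_j)|}.$$
It remains to check that the one-point density $\rho$ of $\mathbb P_N$ is bounded in the bulk. For fixed $y$, the function $z\mapsto\rho(z)e^{\beta|z-y|^2/2}$ is a mixture of exponentials of subharmonic functions, hence subharmonic. Therefore $\rho(y)\le C\,\mathbb E\,\mathsf n(y)\le C$. ∎

### 4.3. Localized translations

**Lemma 4.1.** *Let $|h|\le K$, and let $(y,S)$ be interior, with $S$ large in terms of $K$. There is an area-preserving diffeomorphism $\Theta$, equal to $z\mapsto z+h$ on $B(y,\sqrt S/2)$ and to the identity outside $B(y,S)$, such that*
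$$\mathbb E\big|e^{W(\Theta)}-1\big|\le C_K(\log S)^{-1/2}.$$

*Proof.* Take the origin at $y$ and put $\delta=1/\log S$. Constants may depend on $K$. Let $\ell$ be the linear function with $\nabla^\perp\ell=h$. Let $\theta_0$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. The field
$$w=\nabla^\perp\big(\ell(z)\,\theta_0(\delta\log|z|)\big)$$
is divergence-free and equals $h$ on $B(0,\sqrt S)$. It satisfies $|w|\le C$ and $|\nabla^lw|\le C_l\delta|z|^{-l}$ for $l\ge1$.

Let $\Theta_\pm=\mathrm{id}+v_\pm$ be its flow at times $\pm1$, and put $W_\pm=W(\Theta_\pm)$. With $\psi$ as in the proof of Lemma 2.5,
$$W_++W_-=\frac\beta2\Big(A(v_++v_-)+Q(\psi([v_+]))+Q(\psi([v_-]))\Big).$$
The flow equation shows that $v_\pm\mp w$ are $(\delta,\sqrt S)$-admissible. Corollary 3.2 therefore gives $\mathbb E|A(v_++v_-)|\le C\delta$.

Decompose $\psi([v_\pm])$ with pieces of scales $\sqrt S\le u\le u'$, as in Lemma 2.5. Only $u\le CS$ contributes.

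* If $u\asymp u'$, we obtain $\delta^2u^{-2}$ times a kernel as in Lemma 2.3(ii). By Lemma 2.6 it contributes $O(\delta^2)$ in $L^1$. There are $O(1/\delta)$ such terms.
* Otherwise we obtain $(u')^{-2}$ times a kernel as in Lemma 2.3(i). We use Lemma 2.6 at scale $u$ and Lemma 2.2 at scale $u'$. The contribution is $O(1/u')$ in $L^1$, and these terms sum to $O(S^{-1/2})$.

Thus $\mathbb E(-W_+)+\mathbb E(-W_-)\le C\delta$. Since $\mathbb Ee^{W_\pm}=1$, each summand is a relative entropy and is nonnegative. Pinsker's inequality proves the lemma with $\Theta=\Theta_+$. ∎

If $B(y,S)\subset\kappa_1D$, then $G\circ\Theta=G$. By (2.6), $\mathbb E[G^2e^{W(\Theta)}]=\mathbb EG^2$. For bounded $F$, formula (2.6) and the Cauchy–Schwarz inequality now give
$$\big|\mathbb E[G\,(F\circ\Theta-F)]\big|\le\|F\|_\infty\,\mathbb E\big[G\,|e^{W(\Theta)}-1|\big]\le C_K\|F\|_\infty(\log S)^{-1/4}.\tag{4.4}$$

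### 4.4. Proof of item (ii) of Proposition 1.4

**Step 1. Removal of $\widetilde W$.** Suppose that $\operatorname{sep}(\mathfrak x)\ge20R$. The map $\Phi$ moves points by $O(1/R)$. On $B(x_j,3R)$ it is a radial map about $x_j$ that depends only on $\alpha_j$ and $R$. Hence
$$e^{\beta\alpha_j^2I(\varrho_R)/2}\,f_j\circ\Phi=F_j(X-x_j),$$
where $F_j$ does not depend on $N$ or $\mathfrak x$. The function $F_j$ is a constant times the product, over all particles, of a continuous function with values in $[0,1]$ that equals $1$ outside $B(0,2R)$. So it is bounded, local, and continuous in the vague topology.

By Newton's theorem, (4.1) becomes
$$\widetilde M_N(\mathfrak x):=c_0^{-1}M_N(\mathfrak x)\prod_{i<j}|x_i-x_j|^{\beta\alpha_i\alpha_j}=\mathbb E\big[e^{\widetilde W}G\,\Pi\big],\qquad\Pi=\prod_jF_j(X-x_j).$$

We claim that $\|\Pi\|_4\le R^C$. Near $x_j$ we have $|\Phi(z)-z|\le CR^{-2}|z-x_j|$. By (4.3) and Lemma 2.2, this gives $f_j\circ\Phi\le f_j\exp(\mathsf e_R)$. Fix $p$ and a large constant $R_1\le R$. Since $U\le U_{R_1}+C$,
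$$f_j^p\le Ce^{\beta\nu_j(U)},\qquad\nu_j=p\alpha_j(\varrho_{R_1}-\varrho_R)(\cdot-x_j).$$
The field $\frac12\nabla\log|\cdot|*\nu_j$ is supported in $B(x_j,R)$ and is $(1,R_1)$-admissible. Also $I(\nu_j)\le C\log R$. Formula (2.6) and Corollary 3.2 give $\mathbb Ef_j^p\le R^{C}$, and the claim follows by Hölder's inequality.

By item (i), $\widetilde M_N\le C$ with $C$ independent of $R$. So the event $\{|\widetilde W|\le R^{-\varepsilon/2}\}$ contributes at most $CR^{-\varepsilon/2}$ to $\mathbb E\big[|e^{\widetilde W}-1|\,G\,\Pi\big]$. By (4.2), its complement has probability at most $C\exp(-cR^{\varepsilon/2})$. By Hölder's inequality, the complement contributes at most $R^C\exp(-cR^{\varepsilon/2})$. Hence
$$\big|\widetilde M_N(\mathfrak x)-\mathbb E[G\,\Pi]\big|\le CR^{-\varepsilon/2}.\tag{4.5}$$

**Step 2. The limit measure.** Let $\mathbb Q_N$ be the image of the measure $G\,\mathbb P_N$ under $X\mapsto X-o_N$. By (4.2) and Lemma 2.2, these measures have masses of order one and are tight on the space of locally finite counting measures. Pass to a subsequence along which $\mathbb Q_N\to\mathbb Q$ weakly. This choice does not depend on $R$.

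Apply (4.4) with $y=o_N$ to bounded continuous local functions. Letting first $N$ and then $S$ tend to infinity shows that $\mathbb Q$ is translation invariant.

**Step 3. Decoupling.** Fix $R$ and $K$, and let $F_j^K$ be the mean of $F_j(X+h)$ over $|h|\le K$. Apply (4.4) successively at the points $o_N+x_j$, with $S=\operatorname{sep}(\mathfrak x)/2$. When $S$ is large, each application translates one factor and leaves the others unchanged. In the limit $N\to\infty$ we get
$$\Big|\int\prod_jF_j(X-x_j)\,d\mathbb Q-\int\prod_jF_j^K(X-x_j)\,d\mathbb Q\Big|\le C_{R,K}\big(\log\operatorname{sep}(\mathfrak x)\big)^{-1/4}.$$

By the mean ergodic theorem, $F_j^K$ converges in $L^1(\mathbb Q)$, as $K\to\infty$, to a bounded translation-invariant function $F_j^*$. Since $\mathbb Q$ is invariant, the $L^1$ distance between $F_j^K(X-x_j)$ and $F_j^*$ does not depend on $x_j$. Therefore
$$\lim_{\operatorname{sep}(\mathfrak x)\to\infty}\int\prod_jF_j(X-x_j)\,d\mathbb Q=\int\prod_jF_j^*\,d\mathbb Q=:\Lambda(R).$$

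Together with (4.5), this gives
$$\limsup_{\operatorname{sep}(\mathfrak x)\to\infty}\ \limsup_N\big|\widetilde M_N(o_N+\mathfrak x)-\Lambda(R)\big|\le CR^{-\varepsilon/2}.$$
Since $\widetilde M_N$ does not depend on $R$, the numbers $\Lambda(R)$ converge as $R\to\infty$. Item (ii) thus holds with $\Lambda=c_0\lim_R\Lambda(R)$, and this constant is positive by item (i). ∎
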